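# Efficiency of Maximum Pseudo-Likelihood for Static and Varying-Coefficient Exponential Random Graph Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exponential random graph models (ERGMs) are often fitted by maximum pseudo-likelihood because their likelihood is intractable. We determine what this substitution costs for dense ERGMs with arbitrary subgraph statistics, observed once or repeatedly with varying coefficients. With $K$ networks on $n$ nodes, the maximum pseudo-likelihood estimator (MPLE) attains the minimax rate $(Kn^{4-r})^{-1/2}$, where $r$ is a combinatorial invariant of the model. The upper bound holds at every parameter value. In the stable replica symmetric phase, with coefficients of either sign, we diagonalize the Fisher information and its pseudo-likelihood counterparts at all scales. It follows that the MPLE is asymptotically normal, with covariance within an explicit factor of the Cramér–Rao bound. If the coefficients are constant in time and the statistics are closed under taking subgraphs, as for Markov graphs, the MPLE is fully efficient. Nevertheless, Wilks' theorem fails for the pseudo-likelihood ratio test of temporal heterogeneity. For subgraph-closed models we identify its limit and prove that the parametric bootstrap is valid.

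## 1 Introduction

Ties in a network depend on one another, and the ERGM expresses this dependence through counts of small subgraphs such as stars and triangles [9]. Its normalizing constant is a sum over all graphs. Strauss and Ikeda [21] therefore adapted Besag's pseudo-likelihood [3], which reduces the fit to a logistic regression. The saving matters most for dynamic networks. Lee, Li and Wilson [14] base both estimation and testing in their varying-coefficient ERGM (VCERGM) on it.

The statistical price of this shortcut has remained unclear. Simulations have found the MPLE less efficient than the maximum likelihood estimator (MLE), and its standard errors unreliable [22]. Moreover, a dense ERGM often looks like an Erdős–Rényi graph to leading order [4], so its statistics are nearly collinear. Comparing the two estimators requires relative error bounds in directions whose information differs by powers of $n$.

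In this paper we carry out that comparison. Our main result, Theorem 4, gives the limit laws of both estimators and shows that they are asymptotically equivalent for subgraph-closed models with constant coefficients. It covers a single network from the edge–two-star–triangle model, and sequences of networks from any model. It rests on Theorem 3, which shows that suitably centered subgraph counts are asymptotically orthogonal eigenfunctions of the Glauber dynamics. Theorem 2 determines how many networks are needed, with no assumption on the phase. Theorem 5 settles the calibration of the heterogeneity test of [14] for subgraph-closed models.

Several lines of earlier work are close to ours. Mukherjee and Xu [18] constructed $\sqrt n$-consistent estimators for the ferromagnetic two-star model and left the consistency of the MPLE open. Mukherjee, Sen and Wu [17] proved consistency in the strongly repulsive edge–triangle model, showed that the pseudo-likelihood is ill-conditioned in a ferromagnetic regime, and posed the limit law of the MPLE as a problem. Central limit theorems for subgraph counts appear in [7, 24], and conditionally on the edge count in [8]. Liu, Liu and Lu [15] identified the leading, rank-one term of the Fisher information. Theorem 3 supplies all the remaining directions. Rates for the MPLE in other dependent models are given in [6, 20].

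We also draw on known ideas. Baddeley [2] wrote the pseudo-score as a Markov generator applied to the sufficient statistic. Efficiency has been related to functional inequalities [13], to invariance of the span of the scores [19], and to closure properties of exponential families [16]. Our decomposition extends Janson's for independent edges [12]. Poincaré inequalities for ERGMs go back to [10], and our proof of one uses random pinning as in [1, 5].

Section 2 sets out the model. Section 3 treats estimation and Section 4 testing. Section 5 works out two standard specifications, and Section 6 discusses what remains open. All proofs are in the supplementary material.

## 2 Model

### 2.1 Exponential Random Graph Models

A *motif* is a finite graph with at least one edge and no isolated vertices. It has $v(H)$ vertices and $e(H)$ edges. Let $N(F,H)$ be the number of copies of $F$ in $H$. Let $N_F\asymp n^{v(F)}$ be the number of copies of $F$ in the complete graph on $n$ nodes, which has $N=\binom n2$ dyads. For a network $x\in\{0,1\}^N$ put
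$$h_H(x)=N\cdot N(H,x)/N_H .$$
This is the standardized count of [14], multiplied by $N$. Fix non-isomorphic motifs $H_1,\dots,H_p$, and write $e_k=e(H_k)$ and $h=(h_{H_1},\dots,h_{H_p})^T$. The ERGM is
$$\mathbb P_\phi(X=x)\propto\exp\{\phi^Th(x)\},\qquad \phi\in\mathbb R^p .$$

Let $\mathcal F$ be the set of motifs contained in some $H_k$. The model is **hierarchical** if $\mathcal F=\{H_1,\dots,H_p\}$. Its **order** $r$ is the least integer for which the matrix
$$\big(N(F,H_k)\big)_{v(F)\le r,\ k\le p}$$
has rank $p$. The rows $F=H_1,\dots,H_p$ form a unitriangular matrix, so $r\le\max_kv(H_k)$. Equality holds for hierarchical models.

### 2.2 Varying-Coefficient Exponential Random Graph Models

We observe independent networks $X_t\sim\mathbb P_{\Phi B_t}$, $t=1,\dots,K$. Here $\Phi$ is an unknown $p\times q$ matrix, identified with a vector, and $B_t\in\mathbb R^q$ holds the values of $q$ basis functions at the $t$th observation time. The integer $q$ is fixed, the $B_t$ lie in a fixed compact set $\mathcal B$, and
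$$K^{-1}\sum_tB_tB_t^T\succeq c\,\mathrm{Id}.$$
The sufficient statistic is $\mathbf h=\sum_tB_t\otimes h(X_t)$. A single static network is the case $K=q=1$. Constants $c,C>0$ never depend on $n$ or $K$.

### 2.3 Regular Coefficients

Let $s(z)=-z\log z-(1-z)\log(1-z)$, and let $t(H,W)$ denote the homomorphism density of $H$ in a graphon $W$. Given $\rho\in(0,1)$, set $\sigma^2=\rho(1-\rho)$ and
$$\gamma_0=\sigma^2\sum_k\phi_ke_k(e_k-1)\rho^{e_k-2},\qquad \gamma_1=\sigma^2\sum_k\phi_kN(S_2,H_k)\rho^{e_k-2},$$
where $S_j$ is the star with $j$ edges. We call $\phi$ **regular** if, for some $\rho\in(0,1)$:

- **(R1)** $W\equiv\rho$ is the unique maximizer of $\Psi(W)=\sum_k\phi_kt(H_k,W)+\iint s(W)$;
- **(R2)** $\rho$ is the unique maximizer on $[0,1]$ of $\nu(z)=\frac12\sum_k\phi_k\sum_{v\in H_k}z^{\deg v}\rho^{e_k-\deg v}+s(z)$;
- **(R3)** $\gamma_0<1$ and $\gamma_1<1$.

Condition (R1) is replica symmetry with a single phase. Condition (R2) says that an individual node also prefers density $\rho$, and (R3) excludes criticality. No high-temperature assumption is made.

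**Proposition 1.** *Let $\ell(z)=\sum_k\phi_kz^{e_k}+s(z)$.*

*(i) Suppose that $\phi_k\ge0$ whenever $e_k\ge2$, or that all motifs are stars. Then $\phi$ is regular if $\ell$ has a unique maximizer $\rho$ and $\ell''(\rho)<0$. If the edge is one of the motifs, this holds for almost every value of its coefficient.*

*(ii) Every $\phi$ with $\sum_k|\phi_k|e_k(e_k-1)<4$ is regular.*

## 3 Estimation

### 3.1 Maximum Pseudo-Likelihood

Let $\alpha$ range over the dyads of all $K$ networks. Write $\partial_\alpha f$ for the change in $f$ when $x_\alpha$ goes from 0 to 1, and $\partial_S=\prod_{\alpha\in S}\partial_\alpha$. Let $\pi_\alpha$ be the conditional probability that $X_\alpha=1$ given the other dyads, so that $\operatorname{logit}\pi_\alpha=\Phi^T\partial_\alpha\mathbf h$. The MPLE $\widehat\Phi_{\rm PL}$ maximizes
$$\log\mathrm{PL}(\Phi)=\sum_\alpha\{X_\alpha\log\pi_\alpha+(1-X_\alpha)\log(1-\pi_\alpha)\}.$$
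Put $\xi_\alpha=x_\alpha-\pi_\alpha$, $w_\alpha=\pi_\alpha(1-\pi_\alpha)$ and $Df=\sum_\alpha\xi_\alpha\partial_\alpha f$. Then $-D$ generates the Glauber dynamics, and the pseudo-score is $\mathbf s=D\mathbf h$. The three information matrices are
$$I=\operatorname{Cov}(\mathbf h),\qquad J=\mathbb E\sum_\alpha w_\alpha\,\partial_\alpha\mathbf h\,\partial_\alpha\mathbf h^T,\qquad V=\operatorname{Cov}(\mathbf s).$$

### 3.2 Minimax Rate

**Theorem 2.** *Let $a=Kn^{4-r}$, and let $n$ be sufficiently large.*

*(i) For every bounded set of matrices $\Phi$ there is a constant $C$ with the following property. For every $\Phi$ in the set and $1\le L\le\sqrt a/C$, with probability at least $1-C/L-C/n^2$ the MPLE exists uniquely and*
$$|\widehat\Phi_{\rm PL}-\Phi|\le CL/\sqrt a .$$

*(ii) For every neighborhood of $0$ there is $c>0$ such that every estimator has error at least $c\min(1,a^{-1/2})$, with probability at least $1/4$, at some $\Phi$ in the neighborhood.*

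Thus, as $n\to\infty$, uniformly consistent estimation on a ball around $0$ is possible exactly when $Kn^{4-r}\to\infty$, and the MPLE then has the optimal rate. Part (i) includes critical points, phase coexistence and symmetry-broken phases.

### 3.3 Decomposition of the Information

Consider one network. The map $f\mapsto(\mathbb E\,\partial_Sf)_S$ is unitriangular on multilinear polynomials. Hence there is a unique polynomial $U_F$ such that $\mathbb E\,\partial_SU_F$ equals $N/N_F$ when $S$ is a copy of $F$, and vanishes for every other $S$, including $S=\emptyset$. By exchangeability,
$$h_H-\mathbb Eh_H=\sum_{F\subseteq H}c_{FH}U_F,\qquad c_{FH}=\frac{N_F}{N}\,\mathbb E\,\partial_Sh_H\quad(S\text{ a copy of }F).\tag{1}$$
Here $0\le c_{FH}\le N(F,H)$ and $c_{FF}=1$. Under (R1), $c_{FH}\to N(F,H)\rho^{e(H)-e(F)}$.

Let $m_0(F)$ be the number of edges of $F$ whose two endpoints both have degree one (*isolated* edges). Let $m_1(F)$ be the number with exactly one such endpoint (*pendant* edges). For regular $\phi$ define the positive numbers
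$$\lambda_F=e(F)-m_0(F)\gamma_0-m_1(F)\gamma_1,\qquad \tau_F=\frac{\sigma^{2e(F)}}{(1-\gamma_0)^{m_0(F)}(1-\gamma_1)^{m_1(F)}} .$$

**Theorem 3.** *Let $X\sim\mathbb P_{\phi_n}$, where $\phi_n\to\phi$ and $\phi$ is regular. For all fixed motifs $F,F'$,*
$$\mathbb E\,U_FU_{F'}=\frac{N^2}{\sqrt{N_FN_{F'}}}\big\{\tau_F1_{F=F'}+o(1)\big\},\qquad \|DU_F-\lambda_FU_F\|_2=o(\|U_F\|_2).$$
*Consequently, uniformly in $u\in\mathbb R^p$, the one-network forms $u^TIu$, $u^TJu$ and $u^TVu$ equal*
$$(1+o(1))\sum_{F\in\mathcal F}\lambda_F^{\,j}\,\tau_F\frac{N^2}{N_F}\Big(\sum_kc_{FH_k}u_k\Big)^2\tag{2}$$
*with $j=0$, $1$ and $2$, respectively.*

The component $F$ therefore carries information of order $n^{4-v(F)}$, and the pseudo-score multiplies it by $\lambda_F$.

### 3.4 Efficiency

**Theorem 4.** *Let $n\to\infty$ and $Kn^{4-r}\to\infty$. Suppose $\Phi=\Phi_n\to\Phi_0$, where $\Phi_0b$ is regular for every $b\in\mathcal B$. Let $\lambda_-$ and $\lambda_+$ be the minimum and maximum of $\lambda_F$ over $F\in\mathcal F$ and these coefficient vectors.*

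*(i) The model is locally asymptotically normal, and $I^{1/2}(\widehat\Phi_{\rm ML}-\Phi)\Rightarrow\mathcal N(0,\mathrm{Id})$.*

*(ii) With $\Sigma=J^{-1}VJ^{-1}$, we have $\Sigma^{-1/2}(\widehat\Phi_{\rm PL}-\Phi)\Rightarrow\mathcal N(0,\mathrm{Id})$ and*
$$I^{-1}\preceq\Sigma\preceq(\kappa+o(1))\,I^{-1},\qquad \kappa=\frac{(\lambda_++\lambda_-)^2}{4\lambda_+\lambda_-}.$$

*(iii) If the model is hierarchical and $\Phi B_t$ does not depend on $t$, then*
$$I^{1/2}(\widehat\Phi_{\rm PL}-\widehat\Phi_{\rm ML})\to0\quad\text{in probability}.$$

In case (iii) the MPLE attains the Cramér–Rao bound in every direction at once, although the rates differ between directions. By contiguity, the equivalence persists under local departures from homogeneity.

## 4 Testing for Heterogeneity

Assume $q\ge2$ and $\mathbf 1^Tb=1$ on $\mathcal B$, as holds for B-splines. Homogeneity is the hypothesis $\Phi=\phi\mathbf 1^T$. The statistic of [14] is
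$$Q=2\Big\{\max_\Phi\log\mathrm{PL}(\Phi)-\max_\phi\log\mathrm{PL}(\phi\mathbf 1^T)\Big\}.$$
They calibrate it either by a chi-squared law or by a parametric bootstrap. Composite likelihood ratios generally have weighted chi-squared limits [23]. Here the weights can be computed.

**Theorem 5.** *Let the model be hierarchical, and let $\Phi=\phi_n\mathbf 1^T$ with $\phi_n\to\phi$ regular. If $n\to\infty$ and $Kn^{4-r}\to\infty$, then*
$$Q\Rightarrow\sum_{F\in\mathcal F}\lambda_F\,\chi^2_{q-1,F},$$
*where the chi-squared variables are independent. The full likelihood ratio statistic converges to $\chi^2_{p(q-1)}$. The test that takes its critical value from the law of $Q$ under the null MPLE has asymptotically exact level.*

## 5 Applications

### 5.1 Markov Graphs

The Markov graph model of [9] uses the edge, the stars $S_2,\dots,S_k$ with $k\ge2$, and the triangle. It is hierarchical, of order $k+1$, and its constants are as follows.

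| Motif | Information per network | $\lambda_F$ | $\tau_F$ |
|---|---|---|---|
| Edge | $\asymp n^2$ | $1-\gamma_0$ | $\sigma^2/(1-\gamma_0)$ |
| Star $S_j$ | $\asymp n^{3-j}$ | $j(1-\gamma_1)$ | $\sigma^{2j}/(1-\gamma_1)^j$ |
| Triangle | $\asymp n$ | $3$ | $\sigma^6$ |

At a constant regular coefficient the MPLE is efficient whenever $Kn^{3-k}\to\infty$. For $k=2$, one network suffices.

The triangle coefficient has asymptotic variance $2/(3nK\sigma^6)$. Logistic regression reports $J^{-1}$, which for this coefficient is one third of the true variance. A nominal 95% interval thus has limiting coverage of about 74%.

For $k=2$ and independent edges, $Q\Rightarrow\chi^2_{q-1}+2\chi^2_{q-1}+3\chi^2_{q-1}$. The limiting size of the test based on $\chi^2_{3(q-1)}$ therefore tends to one as $q$ grows. The power study in [14] used the edge statistic alone, whose weight is one, and so could not show this effect.

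### 5.2 The Edge–Triangle Model

This model has order 3 and is not hierarchical. Put
$$\omega_2=3\rho^2/(1-\gamma_1)^2,\qquad \omega_3=\sigma^2,\qquad \lambda_2=2(1-\gamma_1),\qquad \lambda_3=3.$$
The forms (2) are diagonal in the coordinates $(u_1+c_{{\rm edge},\triangle}u_2,\ u_2)$. At a constant regular coefficient, the MLE of the triangle coefficient has asymptotic variance $2/\{3nK\sigma^4(\omega_2+\omega_3)\}$. The relative efficiency of the MPLE is
$$\frac{(\omega_2\lambda_2+\omega_3\lambda_3)^2}{(\omega_2+\omega_3)(\omega_2\lambda_2^2+\omega_3\lambda_3^2)} .$$
This is less than one unless $\gamma_1=-1/2$, so the hierarchical assumption in Theorem 4(iii) cannot be dropped. At independence the efficiency equals $3(1+\rho)^2/\{(1+2\rho)(3+\rho)\}$, which is at least $24/25$.

## 6 Discussion

For dense ERGMs, pseudo-likelihood has the minimax rate. At regular coefficients it loses at most an explicit constant factor, and for hierarchical models with constant coefficients it loses nothing. Its defect is that the usual standard errors and chi-squared tests ignore the factors $\lambda_F$.

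Several questions remain. At non-regular coefficients we prove only the rate in Theorem 2, and we do not claim pointwise efficiency. We have treated the unpenalized estimator with a correctly specified, fixed basis and independent snapshots. Growing bases, Markov dependence in time and sparse networks need further arguments.

## SUPPLEMENTARY MATERIAL

### Elementary Bounds

Coefficients range over a bounded set, and polynomials have bounded degree. Constants may depend on these bounds. We write $\nabla f=(\partial_\alpha f)_\alpha$, and $x^\alpha$ for $x$ with coordinate $\alpha$ flipped. The product rule is
$$\partial_\alpha(fg)=f\,\partial_\alpha g+g(x^\alpha)\,\partial_\alpha f,\qquad g(x^\alpha)=g\pm\partial_\alpha g.$$

Extend $h_H$ multilinearly to $[0,1]^N$. If $S$ is a copy of $F$, then $0\le\partial_Sh_H\le\partial_Sh_H(\mathbf 1)=N\cdot N(F,H)/N_F$. Put $\bar h_S=\sum_{H\in\mathcal F}\partial_Sh_H(\mathbf 1)$, taken to be zero if an index is repeated or $S$ meets two networks. Then
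$$\bar h_\alpha\le C,\qquad\sum_\beta\bar h_{S\beta}\le C\bar h_S,\qquad \bar h_{\alpha\beta}\le\begin{cases}C/n&\text{for adjacent dyads},\\ C/n^2&\text{for disjoint dyads}.\end{cases}$$
In particular, $c\le\pi_\alpha\le1-c$ and $|\partial_\alpha\pi_\beta|\le C\bar h_{\alpha\beta}$. Conditioning on all dyads but $\alpha$ gives $\mathbb E\,\xi_\alpha f=\mathbb E\,w_\alpha\partial_\alpha f$. This and the product rule yield
$$\mathbb E\,fDg=\mathbb E\sum_\alpha w_\alpha\,\partial_\alpha f\,\partial_\alpha g,\tag{3}$$
$$\partial_\alpha Dg=D\partial_\alpha g+\partial_\alpha g-\sum_\beta(\partial_\alpha\pi_\beta)(\partial_\beta g\pm\partial_{\alpha\beta}g).\tag{4}$$

Let $G_f=\sum_{S\ne\emptyset}(\partial_Sf)^2$. Suppose $f$ and $g$ are linear combinations of the $h_F(X_t)$, $F\in\mathcal F$, with coefficients bounded by $\varepsilon_f$ and $\varepsilon_g$. The matrix $(\partial_\beta\partial_Sf)_{\beta,\,S\neq\emptyset}$ has absolute row and column sums at most $C\varepsilon_f$, hence operator norm at most $C\varepsilon_f$. By the product rule, for any family $\mathcal S$ of nonempty sets,
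$$\Big|\nabla\sum_{S\in\mathcal S}\partial_Sf\,\partial_Sg\Big|^2\le C(\varepsilon_f^2G_g+\varepsilon_g^2G_f).\tag{5}$$

### Weighted Inequalities at Arbitrary Coefficients

Call a positive definite matrix function $\Omega(x)$ *tame* if, at every $x$, the numbers
$$\eta_\alpha=\|\Omega(x)^{-1/2}\Omega(x^\alpha)\Omega(x)^{-1/2}-\mathrm{Id}\|$$
satisfy $\sum_\alpha\eta_\alpha^2\le1/4$. For vector-valued $g$, put $\|g\|_\Omega^2=\mathbb E\,g^T\Omega g$ and $\|\nabla g\|_\Omega^2=\sum_\alpha\|\partial_\alpha g\|_\Omega^2$.

**Lemma 6.** *If $\Omega$ is tame and $g$ is a polynomial, then $\|Dg\|_\Omega\le C\|\nabla g\|_\Omega$ and $\|\nabla g\|_\Omega\le C\|g\|_\Omega$.*

*Proof.* By (3), the product rule and Cauchy–Schwarz, every $f$ satisfies
$$\Big|\mathbb E\,f^T\Omega Dg-\mathbb E\sum_\alpha w_\alpha\,\partial_\alpha f^T\Omega(x^\alpha)\,\partial_\alpha g\Big|\le\|f\|_\Omega\|\nabla g\|_\Omega.\tag{6}$$
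Also $\frac12\Omega\preceq\Omega(x^\alpha)\preceq\frac32\Omega$.

We induct on the degree of $g$, the constant case being trivial. Applying both inequalities to each $\partial_\alpha g$ in (4) gives $\|\nabla Dg\|_\Omega\le C\|\nabla g\|_\Omega$. Taking $f=Dg$ in (6) gives
$$\|Dg\|_\Omega^2\le C\|\nabla g\|_\Omega^2+\|Dg\|_\Omega\|\nabla g\|_\Omega,$$
which is the first claim. Taking $f=g$ gives $c\|\nabla g\|_\Omega^2\le\|g\|_\Omega(\|Dg\|_\Omega+\|\nabla g\|_\Omega)$, and the second claim follows. ∎

Iterating with $\Omega=1$ shows that, for polynomials,
$$\mathbb E\,G_f\le C\,\mathbb E|\nabla f|^2\le C\operatorname{Var}f.\tag{7}$$

### Proof of Theorem 2(i)

Let $G=\sum_{S\ne\emptyset}\partial_S\mathbf h\,\partial_S\mathbf h^T$, and let $G_1$ be the part of this sum with $|S|=1$.

*Step 1: a lower bound on $G$.* For one network and $f=u^Th$, counting each copy of $H_k$ once for each copy of $F$ inside it gives
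$$\sum_{S\cong F}\Big(\prod_{\alpha\in S}x_\alpha\Big)\partial_Sf=\sum_kN(F,H_k)\,u_k\,h_{H_k}(x).$$
Apply Cauchy–Schwarz and sum over $F$ with $v(F)\le r$. By the definition of $r$,
$$G_f\ge cn^{-r}\sum_ku_k^2h_{H_k}(x)^2.$$

Each network stochastically dominates an Erdős–Rényi graph of constant density. By Chebyshev's inequality, $\min_kh_{H_k}\ge cN$ outside an event of probability $C/n^2$. By Markov's inequality, with probability $1-C/n^2$ this fails for only a small fraction of the networks. The assumption on the $B_t$ then gives
$$\mathbb P(G\succeq ca\,\mathrm{Id})\ge1-C/n^2.\tag{8}$$
Combining (7) and (8), we record that
$$I\succeq ca\,\mathrm{Id}.\tag{9}$$

*Step 2: self-normalization.* Put $M=G_1+\varepsilon(G+a\,\mathrm{Id})$ with $\varepsilon=C_1a^{-1/2}$. We may assume $\varepsilon L\le1/2$. If $u^TM(x)u=1$, then $|u|^2\le1/(\varepsilon a)$ and $u^TG(x)u\le1/\varepsilon$. Applying (5) to pairs of vectors from an $M(x)$-orthonormal basis gives
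$$\sum_\alpha\|M^{-1/2}(\partial_\alpha M)M^{-1/2}\|^2\le C/(\varepsilon^2a).$$
So $M^{-1}$ is tame when $C_1$ is large. Lemma 6, applied to $\mathbf h$ and repeatedly to its derivatives, yields
$$\mathbb E\,\mathbf s^TM^{-1}\mathbf s+\mathbb E\operatorname{tr}(M^{-1}G)\le C\,\mathbb E\operatorname{tr}(M^{-1}G_1)\le C.$$
By (8) and Markov's inequality, with probability $1-C/L-C/n^2$ we have $\mathbf s^TM^{-1}\mathbf s\le L$ and $G+a\,\mathrm{Id}\preceq LM$. On this event,
$$G_1\succeq\tfrac12M\succeq\frac a{2L}\,\mathrm{Id},\qquad\mathbf s^TG_1^{-1}\mathbf s\le2L.$$

*Step 3: concavity.* For $|\delta|\le1$, Taylor's theorem gives
$$\log\mathrm{PL}(\Phi+\delta)-\log\mathrm{PL}(\Phi)\le\delta^T\mathbf s-c\,\delta^TG_1\delta.$$
The right side is negative on the ellipsoid $\delta^TG_1\delta=C'L$ when $C'$ is large. That ellipsoid lies in the ball $|\delta|\le CL/\sqrt a\le1$. Strict concavity places the unique maximizer inside it. ∎

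### Proof of Proposition 1

Note that $\ell''(\rho)=(\gamma_0-1)/\sigma^2$.

(i) In the ferromagnetic case, Hölder's inequality gives $\Psi(W)\le\iint\ell(W)$, which proves (R1). Since $2N(S_2,H)\le e(H)(e(H)-1)$, we have $\gamma_1\le\gamma_0/2$, which proves (R3). The inequality $z^d\rho^{e-d}\le\frac dez^e+(1-\frac de)\rho^e$ is an equality for the edge motif. It gives $\nu(z)-\nu(\rho)\le\ell(z)-\ell(\rho)$, which proves (R2).

For stars, concavity of $s$ gives $\Psi(W)\le\int\ell\big(\int W(x,y)\,dy\big)dx$, with equality only if almost every row of $W$ is constant. Also $\gamma_1=\gamma_0/2$ and $2\nu(z)=\ell(z)+s(z)-zs'(\rho)$. These give (R1), (R3) and (R2).

The maximum of $\ell$ is convex in the edge coefficient. It is therefore differentiable almost everywhere, and at such points the maximizer is unique. The function $\ell''$ does not involve the edge coefficient and has finitely many zeros, so $\ell'=\ell''=0$ is possible for only finitely many values of that coefficient.

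(ii) Under this condition every maximizer of $\Psi$ is constant, by [4, Theorem 6.2]. Since $s''\le-4$, both $\ell$ and $\nu$ are strictly concave, and $\nu'(\rho)=\ell'(\rho)=0$. Finally, $\sigma^2\le1/4$ gives (R3). ∎

### Typical Networks at Regular Coefficients

Here and in the next two parts we consider one network. Fix a regular $\phi$, and let the true coefficient $\phi'$ lie in a small ball around it. On $[0,1]^N$ define
$$\Gamma_{\alpha\beta}(x)=\frac{\partial\pi_\alpha}{\partial x_\beta}=w_\alpha\,\partial_{\alpha\beta}(\phi'^Th).$$
Let $\Gamma_0$ have entries $\gamma_1/n$ for adjacent dyads, $(\gamma_0-2\gamma_1)/N$ for disjoint dyads, and zero on the diagonal. The adjacency and disjointness matrices of dyads have common eigenspaces, with eigenvalues $(2n-4,\,n-4,\,-2)$ and $(\binom{n-2}2,\,3-n,\,1)$. So the eigenvalues of $\Gamma_0$ tend to $\gamma_0$, $\gamma_1$ and $0$. By (R3), $A=\mathrm{Id}-\Gamma_0$ has spectrum in $[c,C]$ for large $n$.

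Let $\mathcal G_\eta$ be the set of $x\in[0,1]^N$ such that $x-\rho$ has normalized cut norm at most $\eta$, and every $d_i=n^{-1}\sum_jx_{ij}$ is within $\eta$ of $\rho$. This set is convex.

**Lemma 7.** *(a) For every $\eta>0$, if the ball is small and $n$ is large, then $\mathbb P(\mathcal G_\eta)\ge1-e^{-cn}$.*

*(b) For every $\varepsilon>0$, if $\eta$ and the ball are small and $n$ is large, then on $\mathcal G_\eta$*
$$\|\Gamma(x)-\Gamma_0\|\le\varepsilon,\qquad\max_i\frac1n\sum_j(w_{ij}-\sigma^2)^2\le\varepsilon .$$

*Proof.* We use the usual counting rule. Consider an average, over node indices, of a product of bounded factors. On $\mathcal G_\eta$, a factor $x_{uv}$ can be replaced by $\rho$ at cost $O(\eta+1/n)$ in two situations:

- $u$ and $v$ are both averaged, and no other factor depends on both (cut norm);
- $v$ is averaged and occurs in no other factor (degrees).

(a) By [4, Theorem 3.2], an ERGM lies within any fixed cut distance of the maximizers of $\Psi$ with probability $1-Ce^{-cn^2}$. Our normalization changes the exponent by $O(n)$, and replacing $\phi$ by $\phi'$ changes it by $O(|\phi'-\phi|n^2)$. So (R1) gives cut norm at most $\eta'$ with probability $1-e^{-cn^2}$, for any fixed $\eta'>0$ and a small enough ball.

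Condition on the network outside node $i$, with cut norm at most $2\eta'$. Apply the first rule to the edges that avoid $i$. Uniformly in row $i$, the terms of $\phi'^Th$ that involve this row sum to
$$n\{\nu(d_i)-s(d_i)+O(\eta'+|\phi'-\phi|+1/n)\}.$$
There are $e^{ns(z)+O(\log n)}$ rows with $d_i=z$. By (R2), the event $|d_i-\rho|>\eta$ has conditional probability at most $e^{-cn}$ when $\eta'$ and the ball are small. A union bound over $i$ proves (a).

(b) Call a quantity *small* if it tends to zero with $\eta+|\phi'-\phi|+1/n$. Fix $i$. The averages over $j$ of $\partial_{ij}(\phi'^Th)$ and of its square are combinations of densities of simple graphs rooted at $i$. By the two rules they are close to $\sum_k\phi_ke_k\rho^{e_k-1}=\operatorname{logit}\rho$ and to its square. This proves the bound on $w$.

The two rules also show that the matrix
$$\big(n\,\partial_{ij}\partial_{ik}(\phi'^Th)-\gamma_1/\sigma^2\big)_{j,k}$$
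has small average against any bounded weights $a_jb_k$. They apply because the factors $x_{ij}$ and $x_{ik}$ are absent. Likewise the matrix $N\partial_{\alpha\beta}(\phi'^Th)-(\gamma_0-2\gamma_1)/\sigma^2$, restricted to disjoint dyads, has small average against bounded weights $a_\alpha b_\beta$.

For an $m\times m$ matrix $B$ with bounded entries, $\|B/m\|^4\le m^{-4}\operatorname{tr}(BB^T)^2$, which is at most a constant times the largest such average. Both matrices therefore have small normalized operator norm. Replacing $\sigma^2$ by $w_\alpha$ changes each normalized matrix by a small amount in Hilbert–Schmidt norm, by the bound on $w$. Finally, each dyad contains two nodes, so the adjacent part of $\Gamma-\Gamma_0$ has norm at most twice the largest norm of its $n$ blocks. ∎

### A Poincaré Inequality

**Lemma 8.** *If the ball is small and $n$ is large, every function $f$ satisfies*
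$$\operatorname{Var}f\le C\,\mathbb E|\nabla f|^2+e^{-cn}\|f\|_\infty^2 .$$

*Proof.* Assume $\|f\|_\infty\le1$. Choose $\eta$ so that $z^T(\mathrm{Id}-\Gamma(x))z\ge c|z|^2$ on $\mathcal G_\eta$. Let $R$ be a set of $m$ dyads, and let $\mu$ be the conditional law given the other dyads. We first show that
$$|\operatorname{Cov}_\mu(f,X_R)|^2\le C\,\mathbb E_\mu|\nabla_Rf|^2+\frac{Cm}N\operatorname{Var}_\mu f+n^C\mu(\mathcal G_{\eta/2}^c).\tag{10}$$

Let $X,X'$ be independent with law $\mu$, and restrict all vectors and matrices to $R$. Then
$$\xi(X)-\xi(X')=M(X-X'),\qquad M=\mathrm{Id}-\bar\Gamma,\qquad\bar\Gamma=\int_0^1\Gamma(X'+t(X-X'))\,dt.$$
If $X,X'\in\mathcal G_\eta$, convexity gives $\|M^{-1}\|\le C$. In the identity $M^{-1}=\mathrm{Id}+\bar\Gamma+\bar\Gamma M^{-1}\bar\Gamma$, the entries of $\bar\Gamma$ are $O(1/n)$, and its rows and columns have Euclidean norm $O(n^{-1/2})$. Hence
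$$(M^{-1})_{\omega\alpha}=1_{\omega=\alpha}+O(1/n).\tag{11}$$

Let $Y=M^{-1}$ when $X,X'\in\mathcal G_\eta$, and $Y=0$ otherwise. Put $\Delta=f(X)-f(X')$. The matrix $Y$ is symmetric under exchanging $X$ and $X'$. So, up to an error $n^C\mu(\mathcal G_\eta^c)$,
$$\operatorname{Cov}_\mu(f,X_R)=\tfrac12\mathbb E\,\Delta(X-X')=\mathbb E\,\Delta Y\xi(X)=\mathbb E\sum_{\alpha\in R}w_\alpha\big\{\partial_\alpha f\,Y_{\cdot\alpha}+(\Delta\pm\partial_\alpha f)\,\partial_\alpha Y_{\cdot\alpha}\big\},$$
where derivatives act on $X$. The first sum has norm at most $C|\nabla_Rf|$.

If $X,X'\in\mathcal G_{\eta/2}$, every $X^\alpha$ lies in $\mathcal G_\eta$. Then $\partial_\alpha Y_{\cdot\alpha}=-M^{-1}v^\alpha$, where $v^\alpha$ is column $\alpha$ of $(\partial_\alpha M)M(X^\alpha,X')^{-1}$. We have $|\partial_\alpha M_{\beta\omega}|\le C(\bar h_{\alpha\beta}\bar h_{\beta\omega}+\bar h_{\alpha\beta\omega})$. So (11) gives
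$$|v^\alpha_\beta|\le C\bar h_{\alpha\beta}^2+\frac Cn\sum_\omega(\bar h_{\alpha\beta}\bar h_{\beta\omega}+\bar h_{\alpha\beta\omega})\le\frac Cn\bar h_{\alpha\beta}.$$
The second sum therefore has norm at most $C(\sqrt m\,|\Delta|+|\nabla_Rf|)/n$. Outside this event all terms are bounded by $n^C$. This proves (10).

Now reveal the dyads in a uniformly random order, independent of $X$. Let $V_m$ be the expected conditional variance of $f$ when $m$ dyads remain. Revealing $\alpha$ lowers the conditional variance, on average, by $\operatorname{Cov}_\mu(f,X_\alpha)^2/\operatorname{Var}_\mu X_\alpha$, and $\operatorname{Var}_\mu X_\alpha\ge c$. Since $\mathbb E|\nabla_Rf|^2=(m/N)\mathbb E|\nabla f|^2$, (10) and Lemma 7(a) give
$$V_m-V_{m-1}\le\frac CN\big(\mathbb E|\nabla f|^2+V_m\big)+n^Ce^{-cn}.$$
As $V_0=0$ and $V_N=\operatorname{Var}f$, iterating proves the lemma. ∎

**Lemma 9.** *In the same ball, for large $n$ and polynomials $f$:*

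*(a) $\operatorname{Var}f\asymp\mathbb E|\nabla f|^2\asymp\|f\|_*^2$, where $\|f\|_*^2=\sum_{S\ne\emptyset}(\mathbb E\,\partial_Sf)^2$.*

*(b) $\mathbb Ef^4\le C(\mathbb Ef^2)^2$.*

*(c) If $f=u^Th$ and both $\phi'$ and $\phi'+tu$ lie in the ball, then $\operatorname{Var}_{\phi'+tu}f\le C\operatorname{Var}_{\phi'}f$.*

*Proof.* (a) By (7), $\|f\|_*^2\le C\,\mathbb E|\nabla f|^2\le C\operatorname{Var}f$. From $\|f-\mathbb Ef\|_\infty\le\sum_\alpha\|\partial_\alpha f\|_\infty$ and induction on the degree,
$$\|f-\mathbb Ef\|_\infty\le n^C\|f\|_*.\tag{12}$$
This absorbs the error term in Lemma 8, so $\operatorname{Var}f\le C\,\mathbb E|\nabla f|^2$. A second induction gives
$$\mathbb E|\nabla f|^2=\sum_\alpha\{(\mathbb E\,\partial_\alpha f)^2+\operatorname{Var}\partial_\alpha f\}\le C\|f\|_*^2.$$

(b) By induction on the degree, $\||\nabla f|^2\|_2\le\sum_\alpha\|\partial_\alpha f\|_4^2\le C\,\mathbb Ef^2$. Applying (a) to $f^2$ gives $\mathbb Ef^4\le C(\mathbb Ef^2)^2+C(\mathbb Ef^4)^{1/2}\mathbb Ef^2$, which implies (b).

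(c) Let $y(t)=\mathbb E_{\phi'+tu}|\nabla f|^2$. By (a), (5) and (7),
$$|y'|=|\operatorname{Cov}(f,|\nabla f|^2)|\le C|u|\,y.$$
Since $|tu|$ is bounded, $y(t)\le Cy(0)$. Now apply (a). ∎

**Proof of Theorem 2(ii).** By minimality of $r$, there is a unit vector $u$ with $\sum_ku_k2^{-e_k}N(F,H_k)=0$ whenever $v(F)<r$. At the regular point $\phi=0$, the function $f=u^Th$ then has $\mathbb E\,\partial_Sf=0$ for every nonempty $S$ spanning fewer than $r$ nodes. By Lemma 9(a),
$$\operatorname{Var}_0f\le C\sum_{F\in\mathcal F,\ v(F)\ge r}N^2/N_F\le Cn^{4-r}.$$
By Lemma 9(c), the same bound holds at $tu$ for $|t|\le c$. For a unit vector $b\in\mathbb R^q$ and small $\delta$, the Kullback–Leibler divergence between $\Phi=0$ and $\Phi=\delta ub^T$ is thus at most $C\delta^2a$. Take $\delta=c\min(1,a^{-1/2})$ and apply Le Cam's two-point bound. ∎

### Proof of Theorem 3

Let $\mathbf a$ be a symmetric $k$-tensor indexed by dyads, with Euclidean norm $|\mathbf a|$. Let $\mathbf a^\circ$ be the tensor obtained by setting entries with a repeated index to zero. Let $[\mathbf a]$ be the polynomial with $\mathbb E\,\partial_S[\mathbf a]=\mathbf a_S$ for $|S|=k$, and $\mathbb E\,\partial_S[\mathbf a]=0$ for all other $S$. By Lemma 9(a), $\|[\mathbf a]\|_2\asymp|\mathbf a^\circ|$. If $\mathbf a=\mathbf a^\circ$, then $\partial_\alpha[\mathbf a]=[\mathbf a_\alpha]$, where $\mathbf a_\alpha$ is the slice with first index $\alpha$.

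Let $A^{(j)}$ denote $A$ acting on the $j$th index, and let $\mathcal A=\sum_jA^{(j)}$. Then
$$(\mathcal A\mathbf a)_\alpha=\mathcal A\mathbf a_\alpha+\sum_\beta A_{\alpha\beta}\mathbf a_\beta.\tag{13}$$
The rows of $\Gamma_0$ have norm $O(n^{-1/2})$. So, by Cauchy–Schwarz, for $\mathbf a=\mathbf a^\circ$,
$$|\mathcal A\mathbf a-(\mathcal A\mathbf a)^\circ|=O(n^{-1/2})|\mathbf a|.\tag{14}$$

**Lemma 10.** *Uniformly over symmetric tensors $\mathbf a=\mathbf a^\circ$ and $\mathbf b=\mathbf b^\circ$ of fixed orders $k$ and $k'$,*
$$\|D[\mathbf a]-[\mathcal A\mathbf a]\|_2=o(|\mathbf a|),\tag{15}$$
$$\mathbb E[\mathbf a][\mathbf b]=1_{k=k'}\frac{\sigma^{2k}}{k!}\big\langle\mathbf a,(A^{-1})^{\otimes k}\mathbf b\big\rangle+o(|\mathbf a||\mathbf b|).\tag{16}$$

*Proof.* We prove (15) by induction on $k$, the case $k=0$ being trivial. Apply (4) to $g=[\mathbf a]$.

The terms containing $\partial_{\alpha\beta}g$ have total squared $L^2$ norm $O(|\mathbf a|^2/n)$, because $\sum_\beta\bar h_{\alpha\beta}^2\le C/n$. The discrete derivative $\partial_\alpha\pi_\beta$ equals $\Gamma_{\beta\alpha}(x)+O(\bar h_{\alpha\beta}^2)$. By Lemma 7, this matrix can be replaced by $\Gamma_0$ at cost $o(|\mathbf a|)$; the complement of $\mathcal G_\eta$ is negligible by (12). Therefore
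$$\sum_\alpha\Big\|\partial_\alpha D[\mathbf a]-D[\mathbf a_\alpha]-\sum_\beta A_{\alpha\beta}[\mathbf a_\beta]\Big\|_2^2=o(|\mathbf a|^2).$$
By the induction hypothesis, (13) and (14), the gradient of $D[\mathbf a]-[\mathcal A\mathbf a]$ has $L^2$ norm $o(|\mathbf a|)$. This function has mean zero and is bounded by $n^C|\mathbf a|$. Lemma 8 gives (15).

We prove (16) by induction on $k+k'$. It is exact if $k$ or $k'$ is zero. Lemma 7 and exchangeability give $\|w_\alpha-\sigma^2\|_2\to0$. By (15), (3) and Lemma 9(b),
$$\mathbb E[\mathcal A\mathbf a][\mathbf b]=\sigma^2\sum_\alpha\mathbb E[\mathbf a_\alpha][\mathbf b_\alpha]+o(|\mathbf a||\mathbf b|).$$
By symmetry of the tensors, the main term in (16) satisfies this recursion exactly. The induction hypothesis and (14) therefore give (16) with $(\mathcal A\mathbf a)^\circ$ in place of $\mathbf a$. On symmetric tensors with $\mathbf a=\mathbf a^\circ$, the map $\mathbf a\mapsto(\mathcal A\mathbf a)^\circ$ is a compression of $\mathcal A\succeq c\,\mathrm{Id}$. It has a bounded inverse, and (16) follows. ∎

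It remains to compute the action of $A^{(j)}$. Consider orbits $O,O'$ of ordered $k$-tuples of dyads under node permutations, with repeated dyads allowed. The normalized orbit indicators form an orthonormal basis of the invariant tensors, and their number is bounded.

The entry of $\Gamma_0^{(j)}$ between $O$ and $O'$ is a normalized sum of $\Gamma_0(\alpha,\beta)$. Here $\alpha$ and $\beta$ complete a common tuple $R$ of $k-1$ dyads to members of $O$ and $O'$. Suppose that $\alpha$ and $\beta$ have $i$ and $i'$ nodes outside $R$. The normalization is of order $n^{v(R)+(i+i')/2}$, and there are two kinds of terms.

- Terms in which $\alpha,\beta$ are disjoint, or share a node outside $R$, contribute $O(n^{(i+i')/2-2})$.
- Terms in which they share a node of $R$ have $i,i'\le1$, and contribute $O(n^{(i+i')/2-1})$.

The entry is thus $O(n^{-1/2})$, apart from two cases. If $i=i'=2$, then $O=O'$, the $j$th edge is isolated, and summing over $\beta$ gives $\gamma_0+o(1)$. If $i=i'=1$ and the dyads share a node of $R$, then $O=O'$, the $j$th edge is pendant, and the sum is $\gamma_1+o(1)$.

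Hence, for an orbit of distinct dyads, $A^{(j)}1_O=\mu_j1_O+o(|1_O|)$. Here $\mu_j$ equals $1-\gamma_0$, $1-\gamma_1$ or $1$, according as the $j$th edge is isolated, pendant or neither.

Let $1_F$ be the indicator of all orderings of copies of $F$, and let $k=e(F)$. Then $|1_F|^2=k!N_F$ and $U_F=(N/N_F)[1_F]$. Up to errors $o(|1_F|)$,
$$\mathcal A1_F=\lambda_F1_F,\qquad\sigma^{2k}(A^{-1})^{\otimes k}1_F=\tau_F1_F .$$
Lemma 10 now gives both assertions of the theorem. Formula (2) follows from (1) and (3). ∎

### Proof of Theorem 4

Theorem 3 holds along every sequence converging to a regular point. Also $\rho$, the unique maximizer of $\ell$, is continuous on the regular set. By compactness of $\mathcal B$, Theorem 3 and Lemma 9 therefore apply uniformly in $t$.

Let $\mathcal L$ be the space of functions $f=\sum_t\sum_{F\in\mathcal F}b_{tF}U_F(X_t)$, with squared norm $\sum b_{tF}^2\tau_{tF}N^2/N_F$. Here $\tau_{tF}$ and $\lambda_{tF}$ are evaluated at $\Phi_0B_t$. Let $\Lambda$ multiply $b_{tF}$ by $\lambda_{tF}$. It is self-adjoint, with spectrum in $[\lambda_-,\lambda_+]$. By Theorem 3 and independence, the norm of $\mathcal L$ is $1+o(1)$ times the $L^2$ norm, and
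$$\|Df-\Lambda f\|_2=o(\|f\|_2).\tag{17}$$

Call a sequence $f\in\mathcal L$ *diffuse* if its norm is bounded and $\max|b_{tF}|\to0$. This property is preserved by $\Lambda^{\pm1}$. The matrix $(c_{FH})_{F,H\in\mathcal F}$ is bounded and unitriangular. So a diffuse $f$ is a combination of the centered $h_F(X_t)$ with coefficients $o(1)$. In particular, $\max_\alpha\|\partial_\alpha f\|_\infty\to0$.

*Step 1: concentration.* For diffuse $f$ and $g$,
$$\sum_\alpha w_\alpha\,\partial_\alpha f\,\partial_\alpha g-\mathbb E\,fDg\to0\quad\text{in }L^1.\tag{18}$$
Indeed, by Lemma 9(b), replacing $w_\alpha$ by the constant $\sigma^2$ of its network costs $o(1)$ in $L^1$. The resulting sum has variance $o(1)$, by Lemma 9(a), (5) and (7) applied to each network. The mean is identified by (3).

*Step 2: normality.* Let $f$ be diffuse, and put $g=\Lambda^{-1}f$ and $\psi(t)=\mathbb Ee^{itf}$. By (17), (3) and (18), locally uniformly in $t$,
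$$\psi'(t)=i\,\mathbb E\,e^{itf}Dg+o(1)=-t\,\mathbb E\,e^{itf}\sum_\alpha w_\alpha\,\partial_\alpha f\,\partial_\alpha g+o(1)=-t\operatorname{Var}(f)\,\psi(t)+o(1).$$
The second equality uses $\partial_\alpha e^{itf}=it\,e^{itf}\partial_\alpha f+O(t^2(\partial_\alpha f)^2)$. So $f$ is asymptotically normal.

*Step 3: local expansions.* Put
$$Z=I^{-1/2}(\mathbf h-\mathbb E\mathbf h),\quad Z'=I^{-1/2}\mathbf s,\quad\tilde J=I^{-1/2}JI^{-1/2},\quad\tilde V=I^{-1/2}VI^{-1/2}.$$
For fixed $y$, the function $f_y=y^TZ$ is diffuse by (9) and (1). Moreover $y^TZ'=Df_y=\Lambda f_y+o_{L^2}(1)$. By Step 2, $(Z,Z')$ is asymptotically jointly normal.

Lemma 9(c) bounds the variance of $f_y$ along the segment from $\Phi$ to $\Phi+2I^{-1/2}y$. Hence $\mathbb Ee^{2f_y}\le C$, and uniform integrability gives $\log\mathbb Ee^{f_y}\to|y|^2/2$. The log likelihood ratio at $\Phi+I^{-1/2}y$ is therefore
$$y^TZ-\tfrac12|y|^2+o(1).\tag{19}$$
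By Taylor's theorem, $\max_\alpha|\partial_\alpha f_y|\to0$ and (18), the log pseudo-likelihood ratio at the same point is
$$y^TZ'-\tfrac12y^T\tilde Jy+o_P(1).\tag{20}$$
By (17), the spectra of $\tilde J$ and $\tilde V$ lie in $[c,C]$.

Both criteria are concave in $y$. By the convexity lemma [11], such pointwise quadratic expansions hold uniformly on compact sets, and the maximizers agree with those of the quadratics up to $o_P(1)$. Thus
$$I^{1/2}(\widehat\Phi_{\rm ML}-\Phi)=Z+o_P(1),\qquad I^{1/2}(\widehat\Phi_{\rm PL}-\Phi)=\tilde J^{-1}Z'+o_P(1).\tag{21}$$
This proves (i) and the limit law in (ii).

*Step 4: comparison.* By (3), $J=\operatorname{Cov}(\mathbf h,\mathbf s)$, so Cauchy–Schwarz gives $\Sigma\succeq I^{-1}$. Let $E$ be the map $y\mapsto f_y$ into $\mathcal L$. Then
$$E^*E=\mathrm{Id}+o(1),\qquad\tilde J=E^*\Lambda E+o(1),\qquad\tilde V=E^*\Lambda^2E+o(1).$$
Since $\Lambda^2\preceq(\lambda_++\lambda_-)\Lambda-\lambda_+\lambda_-\mathrm{Id}$, Kantorovich's argument gives
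$$\tilde V\preceq(\lambda_++\lambda_-)\tilde J-\lambda_+\lambda_-\mathrm{Id}+o(1)\preceq\kappa\tilde J^2+o(1).$$
This proves (ii).

In case (iii), $(c_{FH_k})$ is square and invertible, and neither it nor $\lambda_F$ depends on $t$. The range of $E$ is then
$$\Big\{\sum_{t,F}(b_F^TB_t)\,U_F(X_t):\ b_F\in\mathbb R^q\Big\},$$
which is invariant under $\Lambda$. Hence $\Lambda E=E(\tilde J+o(1))$, and so $Z'=\tilde JZ+o_P(1)$. Now (21) proves (iii). ∎

### Proof of Theorem 5

Change basis so that $\sum_tB_tB_t^T=K\,\mathrm{Id}$ and the first coordinate of every $B_t$ is 1. Then $J=K\,\mathrm{Id}\otimes J_1$ and $V=K\,\mathrm{Id}\otimes V_1$, where $J_1$ and $V_1$ refer to one network. Split $\mathbf s$ into blocks $\mathbf s_1,\dots,\mathbf s_q\in\mathbb R^p$. Maximizing (20) with and without the null constraint gives
$$Q=\sum_{j=2}^q\mathbf s_j^T(KJ_1)^{-1}\mathbf s_j+o_P(1).$$
By Steps 2 and 3 above, the vectors $(KV_1)^{-1/2}\mathbf s_j$ converge to independent standard normal vectors.

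In a hierarchical model, the main terms of (2) are simultaneously diagonal in the coordinates $\sum_kc_{FH_k}u_k$. So the eigenvalues of $J_1^{-1}V_1$ converge to $(\lambda_F)_{F\in\mathcal F}$, which gives the limit of $Q$. The same argument applied to (19) gives $\chi^2_{p(q-1)}$.

Finally, the null MPLE converges in probability to $\phi$, by Theorem 2 with $q=1$. The limit law of $Q$ is continuous, has a positive density on $(0,\infty)$, and is the same along every sequence $\phi_n\to\phi$. The bootstrap quantiles therefore converge in probability to its quantiles, and the level is asymptotically exact. ∎
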